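\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\D}{\Delta}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ol}[1]{\Omega^{#1}_{\log}}

\newtheorem*{LCC}{The List Coloring Conjecture (LCC)}
\newtheorem*{TPT}{Three Primes Theorem}
\newtheorem*{CI}{Cartier Isomorphism}
\newtheorem*{DIV}{Deligne--Illusie Vanishing}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}

\title{\bf The List Chromatic Index of Dense Multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{list chromatic index} $ch'(G)$ of a multigraph $G$ is the least $k$ such that the edges of $G$ can be properly colored from any lists of size $k$. The List Coloring Conjecture asserts that $ch'(G)$ equals the chromatic index $\chi'(G)$. In 2000, Kahn proved that $ch'(G)\le(1+o(1))\chi'(G)$. We prove that the conjecture holds up to an absolute additive constant for every multigraph with $\chi'(G)\ge 7|V(G)|$. We also prove that it holds exactly when $\chi'(G)$ is a prime which is at least $\max\{\D(G),2|V(G)|\}+3$.
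\end{abstract}

\section{Introduction}

Multigraphs are finite and have no loops. We write $\D(G)$ for the maximum degree of $G$ and $\chi'(G)$ for its chromatic index. The \emph{list chromatic index} $ch'(G)$ is the least $k$ such that, whenever each edge is given a list of $k$ colors, there is a proper edge coloring in which each edge has a color from its list. The central problem about this parameter dates from the 1970s.

\begin{LCC}
Every multigraph $G$ satisfies $ch'(G)=\chi'(G)$.
\end{LCC}

Galvin~\cite{Galvin} proved the LCC for bipartite multigraphs. The polynomial method has settled it for regular planar multigraphs with $\chi'=\D$~\cite{EG}, for complete graphs of odd order~\cite{HJ} or prime degree~\cite{Schauz}, and for some further families~\cite{Jafari}. For simple graphs, Kahn~\cite{Kahn1} proved that $ch'\le\D+o(\D)$, and Molloy and Reed~\cite{MR} reduced the error to $O(\sqrt{\D}\log^4\D)$.

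Multigraphs present an additional difficulty, because their chromatic index depends on dense sets of odd size as well as on degrees. Borodin, Kostochka and Woodall~\cite{BKW} proved that $ch'\le 3\D/2$, and Kahn~\cite{Kahn2} proved the following.

\begin{THM}[Kahn~\cite{Kahn2}]\label{THM:kahn}
For multigraphs, $ch'(G)\le(1+o(1))\chi'(G)$ as $\chi'(G)\to\infty$.
\end{THM}

We replace this error term by a constant whenever the number of vertices is at most one seventh of the number of colors. Nothing is assumed about the underlying simple graph, the odd sets or the individual multiplicities.

\begin{THM}\label{THM:main}
There exists $k_0$ such that for every integer $k\ge k_0$, if $G$ is a multigraph with
\begin{itemize}
\item $\chi'(G)\le k$, and
\item $|V(G)|\le k/7$,
\end{itemize}
then $ch'(G)\le k+26$.
\end{THM}

Greedy coloring deals with $k<k_0$, so we obtain the following.

\begin{COR}\label{COR:main}
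There is an absolute constant $C$ such that every multigraph $G$ satisfies
$$ch'(G)\le\max\{\chi'(G),\,7|V(G)|\}+C.$$
\end{COR}

When the number of colors is prime, our method need not lose any color.

\begin{THM}\label{THM:prime}
Let $p$ be a prime and $G$ a multigraph with $\chi'(G)\le p$, $\D(G)\le p-3$ and $2|V(G)|\le p-3$. Then $ch'(G)\le p$. In particular, such a multigraph satisfies the LCC if $\chi'(G)=p$.
\end{THM}

\subsection{Relations to list linear arboricity}

Our starting point is the paper of Kim and Postle~\cite{KP}. They proved the List Linear Arboricity Conjecture asymptotically by reducing it to list edge coloring. They also asked whether list and ordinary coloring need the same number of colors when the color classes are forests of maximum degree at most $t$. The case $t=1$ is the LCC. For $t=2$, Lang and Postle~\cite{LP} later matched the error term of Molloy and Reed. Without lists, Chen, Folz and Shan~\cite{CFS} recently announced a proof of the Linear Arboricity Conjecture for large $\D$.

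The asymptotic list coloring results above are probabilistic, and their error terms grow with $\D$. Our argument is algebraic.

\subsection{On the number of vertices}

The bound on $|V(G)|$ is a real restriction. Our theorems give nothing new for simple graphs, and they do not improve the bounds on list linear arboricity. The main source of the restriction is a vanishing theorem in characteristic $p$ which we can apply only to varieties of dimension less than $p$. We do not know how to remove it.

\section{Outline and Proof of Theorems~\ref{THM:main} and~\ref{THM:prime}}\label{SEC:outline}

For a set $S$ of vertices, $e(S)$ is the number of edges with both ends in $S$. An \emph{odd cut} is the set of edges leaving a vertex set of odd size.

\subsection{Overview of the polynomial method}

Order the edges of $G$ and give each edge $e$ a variable $x_e$. A \emph{palette} at $v$ is a set $A_v$ of $d(v)$ nonnegative integers, called \emph{ranks}. Given palettes $A=(A_v)$, let
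$$P_A=\prod_{v\in V(G)}\det\big(x_e^{\,a}\big)_{e\ni v,\ a\in A_v}.$$
Let $P_G$ be the case $A_v=\{0,\dots,d(v)-1\}$. It is a product of Vandermonde determinants, so it is nonzero exactly at proper edge colorings. By the theorem of Alon and Tarsi~\cite{AT}, $ch'(G)\le K$ if $P_G$ has a monomial with all exponents less than $K$. Since $P_G$ divides $P_A$, it is enough to find such a monomial in some $P_A$. This freedom is a form of the blocked out-degrees of H\"aggkvist and Janssen~\cite{HJ}.

A \emph{ranking} consists of a bijection from the edges at $v$ to $A_v$, for each $v$. The coefficient of $\prod x_e^{t_e}$ in $P_A$ is a signed count of the rankings in which the two ranks of each edge $e$ add up to $t_e$. We call $G$ \emph{$(K,s)$-good} if this coefficient is nonzero for some $A$ and $t$ with
$$A_v\subseteq\{0,\dots,K-1\}\quad\text{and}\quad K-1-s\le t_e\le K-1$$
for all $v$ and $e$. We abbreviate $(k,0)$-good to \emph{$k$-good}.

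There is another description of $k$-good multigraphs. Orient the edges, and in the complex exterior algebra with generators $\theta_{v,a}$ consider
$$\prod_{uv\in E(G)}\ \sum_{a=0}^{k-1}\theta_{u,a}\theta_{v,k-1-a}.$$
Up to sign, its coefficients are the signed counts with all $t_e=k-1$. Nondegenerate symmetric bilinear forms on $\mathbb{C}^k$ are all equivalent. So $G$ is $k$-good if and only if
\begin{equation}\label{EQ:psi}
\Psi_G=\prod_{uv\in E(G)}\ \sum_{c=1}^{k}\theta_{u,c}\theta_{v,c}\ne0.
\end{equation}
Hence a subgraph of a $k$-good multigraph is $k$-good. Also, a $k$-good multigraph is $(k+1)$-good, as one sees by setting the extra generators to zero.

\subsection{Difficulties for multigraphs}

A $k$-edge-colorable multigraph need not be $k$-good, because the signs may cancel. This happens for $K_{3,3}$ with $k=3$. Glynn~\cite{Glynn} and Schauz~\cite{Schauz} ruled out cancellation in special cases by computing modulo a prime. For a general multigraph we have no closed formula to compute. Moreover, any argument must use the odd sets, since a triangle of multiplicity $\mu$ has degree $2\mu$ and needs $3\mu$ colors. Finally, a computation modulo $p$ only concerns numbers of colors close to $p$.

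\subsection{Resolving the difficulties}

Our main lemma says that cancellation can be removed by deleting a forest.

\begin{LEM}\label{LEM:forest}
Let $p$ be a prime and $G$ a multigraph with $\chi'(G)\le p$, $\D(G)\le p-3$ and $2|V(G)|\le p-3$. Then $G$ contains a forest $F$ such that $G-E(F)$ is $(p-2)$-good.
\end{LEM}

The proof occupies Sections~\ref{SEC:pre}--\ref{SEC:pf}. We extend $G$ to a regular multigraph. Modulo $p$, a signed count with $p-2$ colors becomes an integral of a product $\prod(y_u-y_v)$ over the edges. This integral is a de Rham cohomology class on a moduli space of pointed rational curves, and the multigraph prescribes which poles are allowed. We must show that the class remains nonzero when these poles are allowed. We check this for one explicit example and then move through the perfect matching polytope. The leading part of the class cannot vanish as long as we stay inside the polytope, and a theorem of Deligne and Illusie lets us pass from the leading part to the class itself. The forest appears because the relevant differential forms are indexed by spanning trees.

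The other two lemmas are elementary and are proved in Section~\ref{SEC:combine}. The first combines good multigraphs, and the second restores deleted edges.

\begin{LEM}\label{LEM:stack}
Let $G_1$ and $G_2$ be edge-disjoint multigraphs on the same vertex set, and let $k$ be odd. If $G_1$ is $(K,s)$-good and $G_2$ is $k$-good, then $G_1\cup G_2$ is $(K+k+2,s+1)$-good.
\end{LEM}

\begin{LEM}\label{LEM:restore}
Let $J$ be a subgraph of $G$ which has an acyclic orientation with out-degrees at most $c$, where $c\ge1$. If $G-E(J)$ is $(K,s)$-good and $\D(G)\le K$, then
$$ch'(G)\le K+2\max\{s+c,\,2c-1\}.$$
\end{LEM}

\begin{proof}[Proof of Theorem~\ref{THM:prime}]
Take $F$ from Lemma~\ref{LEM:forest} and orient each of its components towards a root. Apply Lemma~\ref{LEM:restore} with $J=F$, $K=p-2$, $s=0$ and $c=1$.
\end{proof}

For general $k$ we use the following form of Vinogradov's theorem; see~\cite{MMS}.

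\begin{TPT}
Every sufficiently large odd integer $N$ is a sum of three primes, each within $N^{3/5}$ of $N/3$.
\end{TPT}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
Choose primes $p_1,p_2,p_3$, each equal to $k/3+o(k)$, whose sum $N$ is $k+9$ or $k+10$. Grouping the classes of a proper $k$-edge-coloring, split $G$ into spanning subgraphs $G_1,G_2,G_3$ with $\chi'(G_j)\le p_j-3$. As $k$ is large, $2|V(G)|\le2k/7\le p_j-3$. So Lemma~\ref{LEM:forest} gives forests $F_j$ such that $G_j-E(F_j)$ is $(p_j-2)$-good.

Let $J=F_1\cup F_2\cup F_3$. Two applications of Lemma~\ref{LEM:stack} show that $G-E(J)$ is $(N-2,2)$-good. Every subgraph of $J$ has a vertex of degree at most $5$, so $J$ has an acyclic orientation with out-degrees at most $5$. By Lemma~\ref{LEM:restore}, $ch'(G)\le N-2+18\le k+26$.
\end{proof}

\section{Geometric Preliminaries}\label{SEC:pre}

We work over $\overline{\FF}_p$. Let $Y$ be a smooth projective variety of dimension $d$ with a simple normal crossing divisor $D$, called its \emph{boundary}. Write $\Ol{i}=\Omega^i_Y(\log D)$. For a divisor $L$, Serre duality pairs $H^q(\Ol{i}(L))$ with $H^{d-q}(\Ol{d-i}(-L-D))$. A sheaf is \emph{acyclic} if all its cohomology groups, including $H^0$, vanish.

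We need two standard results. For the first see~\cite[Theorem 7.2]{Katz} and~\cite[Lemma 3.3]{Hara}. The second is the form of the theorem of~\cite{DI} given in~\cite[Corollary 3.8]{Hara}.

\begin{CI}
For a divisor $M$, the Frobenius pushforward of the complex $\Ol{\bullet}(pM)$ has cohomology sheaves $\Ol{i}(M)$. The inclusion $\Ol{\bullet}(pM)\subseteq\Ol{\bullet}(pM+(p-1)D)$ is a quasi-isomorphism.
\end{CI}

\begin{DIV}
Suppose that $d<p$ and that $(Y,D)$ lifts to the Witt vectors of length two. If $A$ is an ample $\mathbb{Q}$-divisor whose fractional part is supported on $D$, then $H^q(\Ol{i}(-\lceil A\rceil))=0$ for $i+q<d$.
\end{DIV}

\subsection{Wonderful models}

Let $W$ be a connected multigraph on a set $V$ of $d+2$ vertices. Take coordinates $(y_v)_{v\in V}$ modulo translation and scaling on $\PP^d$. An edge $e=uv$ defines a linear form $\ell_e=y_u-y_v$ and hence a hyperplane. The nonempty intersections of these hyperplanes are the \emph{flats}.

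For each proper subset $S$ of $V$ with $|S|\ge2$ and $W[S]$ connected, the differences of the coordinates in $S$ define a rational map to $\PP^{|S|-2}$. Let $Y(W)$ be the closure of the joint graph of these maps. This is a wonderful model of De Concini and Procesi~\cite{DP}. It is smooth, and the preimage of the hyperplanes is a simple normal crossing divisor $D=\sum D_S$, with one component for each such $S$. The form $\ell_e$ vanishes on $D_S$ to order one if both ends of $e$ are in $S$, and to order zero otherwise. The discrepancy of $D_S$ over $\PP^d$ is $|S|-2$. Let $H$ be the pullback of the hyperplane class.

Let $\sigma$ be a generator of $H^0(\PP^d,\Omega^d(d+1))$. For a spanning tree $T$, put $\ell_T=\prod_{e\in T}\ell_e$. Up to a scalar, $\sigma/\ell_T$ is a product of forms $d\log(\ell_e/\ell_f)$, so it is a section of $\Ol{d}$. In characteristic zero, parts (2) and (3) below are known from~\cite{ESV}.

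\begin{LEM}\label{LEM:arr}
The following hold on $Y(W)$.
\begin{itemize}
\item[(1)] If $1\le a\le i$, then $\Ol{i}(aH-D)$ is acyclic.
\item[(2)] $H^q(\Ol{i}(-D))=0$ for all $i$ and all $q<d$.
\item[(3)] The forms $\sigma/\ell_T$ span $H^0(\Ol{d})$.
\end{itemize}
\end{LEM}

\begin{proof}
Let $Y$ be the maximal model, obtained from $\PP^d$ by blowing up all flats in order of increasing dimension. It arises from $Y(W)$ by successive blow-ups of boundary strata~\cite{DP}. Under such a blow-up, $\Ol{i}$ pulls back to $\Ol{i}$, and $\OO(-D)$ has derived pushforward $\OO(-D)$. So we may compute the cohomology of $\Ol{i}(aH-D)$ on $Y$.

The closed strata $Y_c$ are indexed by chains $c$ of flats, with $Y_\emptyset=Y$. The stratum $Y_c$ maps to the smallest member $F_c$ of $c$, where $F_\emptyset=\PP^d$. The sheaf $\Ol{i}(-D)$ is resolved by the complex of restriction maps with terms $\bigoplus_{|c|=j}\Omega^i_{Y_c}$. Write $R(U)=R\Gamma(U,\Omega_U^i(aH))$. We claim that pullback gives a quasi-isomorphism
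$$\operatorname{Tot}_c R(F_c)\longrightarrow\operatorname{Tot}_c R(Y_c).$$
Both sides are defined after each blow-up in the construction of $Y$, using the flats treated so far. We use induction on $d$ and on the number of blow-ups. When a flat $F$ is treated, the center $C$ is the maximal model of $F$, and it is transverse to the current strata. The blow-up formula for Hodge cohomology~\cite[Chapter IV]{Gros} gives exact triangles
$$R(Y_c)\longrightarrow R(\widetilde Y_c)\oplus R(Y_c\cap C)\longrightarrow R(\widetilde Y_c\cap D_F).$$
Thus the new right side is the homotopy fiber of the restriction from the old right side to the corresponding complex for $C$. The left side has the same description with $F$ in place of $C$. The claim follows.

For $1\le a\le i$, the sheaf $\Omega^i(a)$ is acyclic on every projective space, by Bott's formula. This proves (1).

For $a=0$, the complex $R(F_c)$ has one-dimensional cohomology in degree $i$ if $\dim F_c\ge i$, and is zero otherwise. So the left side is a shift of the augmented cochain complex of the poset of flats of dimension at least $i$. This poset is the proper part of a truncated geometric lattice. By Folkman's theorem~\cite{Folkman}, cohomology occurs only at $|c|=d-i$, which is total degree $d$. This proves (2).

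For $i=0$ this cohomology has dimension $|\mu|$, where $\mu$ is the M\"obius number of the lattice of the arrangement. By duality, $H^0(\Ol{d})$ has dimension $|\mu|$. Over any field, the functions $1/\ell_T$ span a space of this dimension~\cite[Section 3.5]{OT}. This proves (3).
\end{proof}

\subsection{Pointed rational curves}

For a finite set $I$ with $|I|\ge3$, let $X_I=\overline{M}_{0,I}$ be the moduli space of stable rational curves marked by $I$. We use the following facts~\cite{Kapranov,Keel}.

For each $r\in I$, the variety $X_I$ is $Y(W)$ for the complete graph $W$ on $I-r$. We write $H_r$ for the resulting class $H$. The variety and its boundary lift to $\mathbb{Z}$. The Picard group is torsion-free and generated by the boundary divisors $D_S=D_{I\setminus S}$, where $2\le|S|\le|I|-2$. We have
$$D_S\cong X_{S+\bullet}\times X_{(I\setminus S)+\bullet},$$
where $\bullet$ is a new marked point. The other boundary divisors that meet $D_S$ cut out the boundary divisors of the two factors. If $r\notin S$, then $H_r$ restricts to the class $H_r$ of the second factor.

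Say that a divisor $L$ \emph{has level less than $a$} if $\Ol{i}(L)$ is acyclic for every $i\ge a$. The restriction of $\Ol{i}$ to $D_S$ is an extension of the sheaf $\Ol{i-1}$ of $D_S$ by the sheaf $\Ol{i}$ of $D_S$. So the K\"unneth formula gives the following.
\begin{itemize}
\item[($*$)] Suppose $L|_{D_S}=L_1\boxtimes L_2$, where $L_j$ has level less than $a_j$. Then for $i\ge a_1+a_2$, the inclusion $\Ol{i}(L-D_S)\subseteq\Ol{i}(L)$ is an isomorphism on cohomology.
\end{itemize}

Let $\beta$ give a positive real weight to each pair in $I-r$. Write $\beta(S)$ for the total weight of the pairs in $S$, and $|\beta|=\beta(I-r)$. Put $\rho(x)=\lceil x\rceil-x$. For an integer $a$, define
\begin{equation}\label{EQ:L}
L(a,\beta)=aH_r-\sum_{S\subseteq I-r}\lceil\beta(S)\rceil D_S
=(a-|\beta|)H_r-\sum_{S\subseteq I-r}\rho(\beta(S))D_S.
\end{equation}
The second equality is in $\operatorname{Pic}(X_I)\otimes\mathbb{R}$. It holds because the divisor of each $y_u-y_v$ has class $H_r$.

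\begin{LEM}\label{LEM:level}
If $a\ge|\beta|$, then $L(a,\beta)$ has level less than $a$.
\end{LEM}

\begin{proof}
We use induction on $|I|$. Note that $a\ge1$. If $|I|=3$, then $X_I$ is a point and there is nothing to prove.

For very small weights, $L(a,\beta)=aH_r-D$, and Lemma~\ref{LEM:arr}(1) applies. Now increase the weights along a generic path, ending at weights just below $\beta$ which give the same ceilings as $\beta$. The divisor changes only when the current weights $\gamma$ have $\gamma(S)$ equal to an integer $j$, and this happens for one $S$ at a time. It then changes from $L(a,\gamma)$ to $L(a,\gamma)-D_S$.

At that moment, the coefficient of $D_S$ in the last expression of~(\ref{EQ:L}) is zero. Restricting that expression gives
$$L(a,\gamma)|_{D_S}=L(j,\gamma|_S)\boxtimes L(a-j,\gamma/S).$$
Here the reference points are $\bullet$ and $r$ respectively, and $\gamma/S$ is obtained by contracting $S$ to $\bullet$ and adding parallel weights. By induction, the two factors have levels less than $j$ and $a-j$. By ($*$), the cohomology for $i\ge a$ does not change.
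\end{proof}

\section{Finding a Spanning Tree}\label{SEC:tree}

In this section and the next, $p$ is a prime, $k=p-2$, and $m\ge2$ is an integer with $2m+1\le k$. Let
$$V=\{0,a_1,b_1,\dots,a_m,b_m\},\qquad I=V\cup\{\infty\},\qquad d=2m-1.$$
We normalize $y_0=0$. Define a linear functional $\Lambda$ on polynomials over $\FF_p$ by
$$\Lambda\Big(\prod_{i=1}^m y_{a_i}^{\,j_i}\,y_{b_i}^{\,k-j_i}\Big)=\prod_{i=1}^m\frac1{j_i+1}\qquad(0\le j_i\le k),$$
and by $\Lambda=0$ on all other monomials. Thus $\Lambda$ takes the part of degree $k$ in each pair of variables, sets $y_{b_i}=1$, and integrates each $y_{a_i}$ from $0$ to $1$. We will use the following consequence of Wilson's theorem:
\begin{equation}\label{EQ:wilson}
j!\,(p-1-j)!\equiv(-1)^{j+1}\pmod p\qquad(0\le j<p).
\end{equation}

\begin{PROP}\label{PROP:tree}
Let $G^+$ be a $p$-regular multigraph on $I$ in which every odd cut has at least $p$ edges. Suppose $G^+$ contains the edges $0a_i$, $0b_i$ and $a_ib_i$ for every $i$. Then $W=G^+-\infty$ has a spanning tree $T$ such that
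$$\Lambda\Big(\prod_{e\in E(W)\setminus T}\ell_e\Big)\ne0.$$
\end{PROP}

Our use of the Cartier isomorphism together with vanishing is modeled on Hara's argument in~\cite{Hara}. We begin with the explicit example.

\begin{LEM}\label{LEM:example}
Let $r=k-2m-1$ and $Q_0=\prod_{\{u,v\}\subseteq V}(y_u-y_v)\prod_{i}(y_{a_i}-y_{b_i})^r$. Then $\Lambda(Q_0)\ne0$.
\end{LEM}

\begin{proof}
The first product is $\pm\det(y_v^{\,j})$, where $v\ne0$ and $1\le j\le2m$. A term of this determinant contributes only if each pair $a_i,b_i$ receives exponents $j,j'$ with $j+j'=2m+1$. By~(\ref{EQ:wilson}), such a pair contributes
$$\int_0^1t^j(t-1)^r\,dt=\frac{(-1)^rj!\,r!}{(p-1-j')!}=(-1)^{r+j'+1}j!\,j'!\,r!\ne0.$$
Exchanging $j$ and $j'$ changes both this sign and the sign of the permutation. Permuting the pairs changes neither. So the $2^mm!$ contributing terms are equal and nonzero, and $p$ does not divide $2^mm!$.
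\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:tree}]
Let $Y=Y(W)$ and $X=X_I$, with $H=H_\infty$. Projection gives a birational morphism $\pi:X\to Y$. On either variety, for a divisor $B$ supported on the boundary, let
$$\C(B)=\Ol{\bullet}(-pmH+B).$$
These are subcomplexes of the complex of rational forms with values in $\OO(-pmH)$, with its canonical connection. We write $\tau_{\le m}$ for canonical truncation.

\medskip\noindent\emph{Step 1: $\Lambda$ comes from a de Rham class.}
Consider $\PP^1$ with coordinate $t$ and boundary $D=\{0,1,\infty\}$. The space $H^0(\Omega^1(p))$ consists of the forms $q(t)\,dt$ with $\deg q\le k$. By duality, integration from $0$ to $1$ is an element of $H^1(\OO(-p))$. It kills $dR$ whenever $R\in H^0(\OO(p)(-D))$, because $R(0)=R(1)=0$. So it maps to zero in $H^1(\Ol{1}(-p))$, and it lifts to a class $\lambda\in\HH^1(\PP^1,\Ol{\bullet}(-p))$.

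Let $Z$ be the closure of the graph of the rational map $\PP^d\dashrightarrow(\PP^1)^m$ with components $f_i=[y_{a_i}:y_{b_i}]$. It is a toric $\PP^{m-1}$-bundle over $(\PP^1)^m$, with homogeneous coordinates $s_i,u_i,v_i$ such that $y_{a_i}=s_iu_i$ and $y_{b_i}=s_iv_i$. Let $h_i$ be the class of $f_i^*\OO(1)$. The \v{C}ech cocycle $1/(s_1\cdots s_m)$ defines a class
$$\kappa\in H^{m-1}\big(Z,\OO(-mH+\textstyle\sum_i h_i)\big).$$

Since $W$ contains the triangles $0a_ib_i$, there is a birational morphism $Y\to Z$, and each $f_i^{-1}\{0,1,\infty\}$ lies in the boundary of $Y$. So we can form on $Y$ the cup product
$$\eta=\kappa^{(p)}\cup f_1^*\lambda\cup\dots\cup f_m^*\lambda\ \in\ \HH^d\big(\tau_{\le m}\C(0)\big),$$
where $\kappa^{(p)}$ is the Frobenius pullback of $\kappa$. It lies in this truncation because $\kappa^{(p)}$ comes from $\tau_{\le0}$ and each $f_i^*\lambda$ comes from $\tau_{\le1}$. We also write $\eta$ for its pullback to $X$ and for its images in larger complexes.

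Let $\eta_0\in H^d(\OO(-pmH))$ be the image of $\eta$ under projection to the degree zero term. It is pulled back from the class on $Z$ represented by
$$\pm\prod_{i=1}^m\Big(s_i^{-p}\sum_{j=0}^k\frac{u_i^{-j-1}v_i^{-(k-j)-1}}{j+1}\Big).$$
The form $\sigma$ pulls back to $s_1\cdots s_m$ times the Euler form of $Z$, and Serre duality on $Z$ extracts the coefficient of $\prod(s_iu_iv_i)^{-1}$. Birational pullback preserves the duality pairing. So, after scaling $\sigma$, on both $X$ and $Y$ we have
\begin{equation}\label{EQ:pair}
\langle\eta_0,Q\sigma\rangle=\Lambda(Q)\qquad\text{for every homogeneous $Q$ of degree $km$.}
\end{equation}

\medskip\noindent\emph{Step 2: weights.}
In Steps 2--5 we work on $X$. For weights $\alpha$ on the pairs of $I$, let $\partial_\alpha(S)$ be the total weight of the pairs with exactly one element in $S$. Let $\mathcal{P}$ be the set of positive weights with $\partial_\alpha(\{v\})=1$ for all $v\in I$, and with $\partial_\alpha(S)>1$ for all $S$ of odd size between $3$ and $|I|-3$. This set is convex and relatively open. It contains the constant weight $\alpha_*=1/(2m+1)$.

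A \emph{wall} is a set on which $\alpha(S)$ has a given integer value, where $2\le|S|\le|I|-2$. Different partitions $\{S,I\setminus S\}$ give nonparallel hyperplanes. To see this, move weight $\varepsilon$ from two pairs $wy,xz$ to the pairs $wx,yz$. Then $\alpha(S)$ changes by $\varepsilon$ if $S$ splits these four points as $wx|yz$, by $-\varepsilon$ if it splits them as $wy|xz$, and not at all otherwise. So the direction of a wall determines all such splits, and they determine the partition.

Call $\alpha\in\mathcal{P}$ \emph{generic} if it lies on no wall. Every $\alpha\in\mathcal{P}$ has $\alpha(V)=m$, and we put $L_\alpha=L(m,\alpha|_V)$. For generic $\alpha$, put
$$B_\alpha=p\sum_{S\subseteq V}\lfloor\alpha(S)\rfloor D_S,\qquad M_\alpha=-L_\alpha-D.$$
Then $\C(B_\alpha)=\Ol{\bullet}(pM_\alpha)$. By Lemma~\ref{LEM:level} and duality, $\Ol{i}(M_\alpha)$ is acyclic for $i\le d-m=m-1$. The Cartier isomorphism therefore gives
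\begin{equation}\label{EQ:lead}
\HH^d\big(\tau_{\le m}\C(B_\alpha)\big)\cong H^{m-1}\big(\Ol{m}(M_\alpha)\big).
\end{equation}
We say that $\eta$ \emph{survives at $\alpha$} if it is nonzero in this group.

\medskip\noindent\emph{Step 3: $\eta$ survives at some generic point.}
Let $G_0$ be the complete graph on $I$ together with $k-2m-1$ further copies of the matching $\{0\infty,a_1b_1,\dots,a_mb_m\}$. It is $k$-regular, and its odd cuts have at least $k$ edges. Identifying a multigraph with its vector of multiplicities, we have $(G_0+2\alpha_*)/p\in\mathcal{P}$.

For $2\le|S|\le2m$ we have $2\alpha_*(S)<|S|-1$. So a generic $\alpha$ close to this point satisfies $p\alpha(S)<e_{G_0}(S)+|S|-1$, and hence
$$p\lfloor\alpha(S)\rfloor\le e_{G_0}(S)+|S|-2.$$
For $S\subseteq V$, the right side is the order of vanishing of $Q_0\sigma$ along $D_S$. Thus $Q_0\sigma$ is a section of $\Omega^d_X(pmH-B_\alpha)$. By~(\ref{EQ:pair}) and Lemma~\ref{LEM:example}, $\eta_0$ is nonzero in $H^d(\OO(-pmH+B_\alpha))$. So $\eta$ survives at $\alpha$.

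\medskip\noindent\emph{Step 4: $\eta$ survives at every generic point.}
Any two generic points are joined by a path in $\mathcal{P}$ which crosses one wall at a time. Let $\alpha$ be a crossing point, with $\alpha(S)$ an integer and $S\subseteq V$. The divisors on the two sides are $L_\alpha$ and $L_\alpha-D_S$.

For every $U\subseteq I$, the difference $\alpha(U)-\alpha(I\setminus U)=|U|-m-1$ is an integer. So in the expression $L_\alpha=-\sum\rho(\alpha(U))D_U$ given by~(\ref{EQ:L}), we may use either side of each partition. Restricting to $D_S$, and taking $\bullet$ as the reference point on \emph{both} factors, we get
$$L_\alpha|_{D_S}=L\big(\alpha(S),\alpha|_S\big)\boxtimes L\big(\alpha(I\setminus S),\alpha|_{I\setminus S}\big).$$

Now $\partial_\alpha(S)=|S|-2\alpha(S)$ is a positive integer with the parity of $|S|$. By the definition of $\mathcal{P}$ it is not $1$. Hence
$$\alpha(S)+\alpha(I\setminus S)=m+1-\partial_\alpha(S)\le m-1.$$
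By Lemma~\ref{LEM:level} and ($*$), the inclusion $\Ol{m-1}(L_\alpha-D_S)\subseteq\Ol{m-1}(L_\alpha)$ is an isomorphism on cohomology. By duality, the natural map between the groups~(\ref{EQ:lead}) on the two sides of the wall is an isomorphism. It takes $\eta$ to $\eta$, which proves the claim.

\medskip\noindent\emph{Step 5: removing the truncation.}
Let $\alpha$ be generic and rational, and let $A_0$ be an ample divisor supported on the boundary. For small rational $\varepsilon>0$, put
$$A=L_\alpha+\sum_{S\subseteq V}\rho(\alpha(S))D_S+\varepsilon A_0.$$
By~(\ref{EQ:L}), $A$ is ample. Since $0<\rho(\alpha(S))<1$, we have $-\lceil A\rceil=M_\alpha$. As $d<p$, Deligne--Illusie vanishing gives $H^q(\Ol{i}(M_\alpha))=0$ for $i+q=d-1$. Therefore $\HH^{d-1}(\tau_{>m}\C(B_\alpha))=0$, and the group~(\ref{EQ:lead}) injects into $\HH^d(\C(B_\alpha))$. By Step 4 and the quasi-isomorphism stated with the Cartier isomorphism,
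\begin{equation}\label{EQ:nonzero}
\eta\ne0\quad\text{in}\quad\HH^d\big(X,\C(B_\alpha+(p-1)D)\big).
\end{equation}

\medskip\noindent\emph{Step 6: returning to $W$.}
The point $G^+/p$ lies in the closure of $\mathcal{P}$, as one sees by moving it towards $\alpha_*$. Choose a generic rational $\alpha\in\mathcal{P}$ so close to it that $p\alpha(S)>e_W(S)-1$ for all $S\subseteq V$. Then
\begin{equation}\label{EQ:poles}
e_W(S)-1\le p\lfloor\alpha(S)\rfloor+p-1.
\end{equation}

The polynomial $P=\prod_{e\in E(W)}\ell_e$ has degree $pm$. Let $B$ be its divisor on $Y$, whose support is the boundary $D_Y$. The coefficient of $D_S$ in $\pi^*(B-D_Y)$ is zero if $e_W(S)=0$, and is at most $e_W(S)-1$ otherwise. By~(\ref{EQ:poles}), pullback maps $\C(B-D_Y)$ into the complex in~(\ref{EQ:nonzero}). So $\eta$ is nonzero in $\HH^d(Y,\C(B-D_Y))$.

Since $B$ has class $pmH$, the terms of $\C(B-D_Y)$ are isomorphic to $\Ol{i}(-D_Y)$. By Lemma~\ref{LEM:arr}(2), $\HH^d(Y,\C(B-D_Y))$ injects into $H^d$ of the degree zero term. So $\eta_0$ is nonzero there, and it pairs nontrivially with some section of $\Ol{d}(pmH-B)$. By Lemma~\ref{LEM:arr}(3), these sections are spanned by the forms $P\sigma/\ell_T$. By~(\ref{EQ:pair}), $\Lambda(P/\ell_T)\ne0$ for some spanning tree $T$.
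\end{proof}

\section{From Integrals to Edge Colorings}\label{SEC:pf}

We now relate $\Lambda$ to signed counts and prove Lemma~\ref{LEM:forest}. The next lemma is a Pfaffian analogue of Glynn's congruence for the $(p-1)$st power of the determinant~\cite{Glynn}.

\begin{LEM}\label{LEM:pf}
Let $U$ be a multigraph on $V$ with $km$ edges and $\D(U)\le k$, and let $Q=\prod_{e\in E(U)}\ell_e$. If $\Lambda(Q)\ne0$, then $U$ is $k$-good.
\end{LEM}

\begin{proof}
Join each $v\in V$ to $\infty$ by $k-d_U(v)$ edges. The result $\widehat U$ is $k$-regular, and it is enough to show that $\widehat U$ is $k$-good. Order $I$, and give each edge $e$ of $\widehat U$ a variable $z_e$. Let $\mathbf{Z}$ be the skew-symmetric matrix whose $uv$ entry, for $u<v$, is the sum of the variables of the edges joining $u$ and $v$.

The element $\Psi_{\widehat U}$ of~(\ref{EQ:psi}) is the coefficient of $\prod z_e$ in $\prod_{c=1}^k\exp(\sum_{u<v}\mathbf{Z}_{uv}\theta_{u,c}\theta_{v,c})$. So its only possible nonzero coefficient is $\pm\nu$, where $\nu$ is the coefficient of $\prod z_e$ in $\operatorname{Pf}(\mathbf{Z})^k$. We show that $p$ does not divide the integer $\nu$.

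Let $\mathbf{A}$ be the skew-symmetric matrix with $\mathbf{A}_{ab}=1=-\mathbf{A}_{ba}$ for $(a,b)=(0,\infty),(a_1,b_1),\dots,(a_m,b_m)$, and with all other entries zero. By degree, $\nu$ is also the coefficient of $\prod z_e$ in $\operatorname{Pf}(\mathbf{A}+\mathbf{Z})^k$. Modulo $p$ and the squares $z_e^2$, we have $\operatorname{Pf}(\mathbf{A}+\mathbf{Z})^p=\pm1$. Hence, in this quotient,
$$\operatorname{Pf}(\mathbf{A}+\mathbf{Z})^{p-2}=\pm\det(\mathbf{A}+\mathbf{Z})^{-1}=\pm\det(1-\mathbf{AZ})^{-1}.$$

Take commuting variables $\phi_v,\bar\phi_v$ for $v\in I$. Let $\E$ be the linear functional sending $\prod\phi_v^{j_v}\bar\phi_v^{j_v}$ to $\prod j_v!$ and all other monomials to zero. MacMahon's master theorem says that $\det(1-\mathbf{M})^{-1}=\E\exp(\bar\phi^{\mathsf T}\mathbf{M}\phi)$ as formal power series. For each of the $m+1$ pairs $(a,b)$ above, put $\xi_b=\bar\phi_a$ and $\xi_a=-\bar\phi_b$. Write $[uv]=\xi_u\phi_v-\xi_v\phi_u$. Then $\bar\phi^{\mathsf T}\mathbf{AZ}\phi=\sum_{e=uv}z_e[uv]$, and so
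$$\nu\equiv\pm\,\E\prod_{uv\in E(\widehat U)}[uv]\pmod p.$$

The product has degree $k$ in $(\phi_v,\xi_v)$ for each $v$, and $\E$ can be applied one pair $(a,b)$ at a time. On such a pair it sends $\phi_a^j\xi_a^{k-j}\phi_b^{k-j}\xi_b^j$ to
$$(-1)^{k-j}j!\,(k-j)!\equiv-\frac1{j+1}\pmod p,$$
by~(\ref{EQ:wilson}), and it kills the other monomials. Over $\mathbb{Q}$ this is the operator $\frac1{k!}(\partial_{\phi_a}\partial_{\xi_b}-\partial_{\xi_a}\partial_{\phi_b})^k$. Like the brackets $[uv]$, it is invariant under $SL_2$ acting simultaneously on all the vectors $(\phi_v,\xi_v)$.

Apply $\E$ to the $m$ pairs $(a_i,b_i)$. What remains is an $SL_2$-invariant of two vectors, of degree $k$ in each. So it equals $c\,[0\infty]^k$ for an integer $c$. Evaluating at $(\phi_0,\xi_0)=(0,1)$ and $(\phi_\infty,\xi_\infty)=(1,0)$ shows that $c\equiv\pm\Lambda(Q)\pmod p$. Finally, $\E[0\infty]^k=\pm(k+1)!=\pm(p-1)!$. Thus $\nu\equiv\pm\Lambda(Q)\not\equiv0\pmod p$.
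\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:forest}]
Let $V(G)=\{a_1,\dots,a_m\}$. We may assume $m\ge2$, and we have $2m+1\le p-2$. Take a second copy of $G$ on $\{b_1,\dots,b_m\}$, and join $a_i$ to $b_i$ by $p-d_G(a_i)\ge3$ edges. This multigraph is $p$-regular. It is also $p$-edge-colorable: color the two copies alike and put the missing colors on the new edges. So its odd cuts have at least $p$ edges.

Now delete two of the edges $a_ib_i$ for each $i$. Join each of $0$ and $\infty$ to all the vertices $a_i$ and $b_i$, and join $0$ to $\infty$ by $p-2m$ edges. The result $G^+$ is $p$-regular.

Consider the cut of a set $S$ of odd size. Passing to the complement if necessary, assume $\infty\notin S$. Suppose $0\notin S$. Each pair $a_i,b_i$ separated by $S$ has lost two edges of the cut, but its member in $S$ has gained two. Suppose instead $0\in S$. Then the cut contains the $p-2m$ edges $0\infty$, and one of $0v$ and $\infty v$ for each of the other $2m$ vertices $v$. In both cases the cut has at least $p$ edges.

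So Proposition~\ref{PROP:tree} gives a spanning tree $T$ of $W=G^+-\infty$. The multigraph $W$ has $pm$ edges and maximum degree at most $p-1$. Hence $W-E(T)$ has $km$ edges and maximum degree at most $k$. By Lemma~\ref{LEM:pf}, it is $k$-good. Its subgraph $G-E(F)$, where $F=T\cap G$, is then $k$-good as well.
\end{proof}

\section{Combining the Pieces}\label{SEC:combine}

In both remaining proofs, we choose palettes and exponents which force each part of the multigraph to use its own ranks.

\begin{proof}[Proof of Lemma~\ref{LEM:stack}]
Write $k+1=2w$, so that $G_2$ is $2w$-good. Take palettes and exponents which witness this, and palettes and exponents which witness that $G_1$ is $(K,s)$-good. Put $N=K+2w$.

Add $w$ to every rank of $G_1$, and add $2w$ to its exponents. These exponents now lie between $N-1-s$ and $N-1$. For $G_2$, leave the ranks below $w$ unchanged and add $K+1$ to the others. Two ranks with sum $2w-1$ include exactly one below $w$, so the exponents of $G_2$ become $N$. Neither signed count has changed.

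Call the ranks $i$ and $N-i$, for $0\le i<w$, \emph{outer}. The palettes of $G_2$ consist of outer ranks, and those of $G_1$ contain none. Since $G_2$ has a ranking with all sums $N$, the ranks $i$ and $N-i$ occur in equally many palettes.

At each vertex, take the union of the two palettes. Consider a ranking of $G_1\cup G_2$ with the chosen exponents. We show by induction on $i<w$ that the ranks $i$ and $N-i$ occur only on edges of $G_2$. An edge of $G_1$ with rank $N-i$ at one end would have a rank less than $i$ at the other, which is impossible by induction. So every occurrence of $N-i$ is on an edge of $G_2$ whose other end has rank $i$. By the equality of counts, this uses every occurrence of $i$.

The outer ranks therefore fill all ends of the edges of $G_2$. So the signed count for $G_1\cup G_2$ is, up to sign, the product of the two original counts. All ranks are at most $N$, and all exponents lie between $N-1-s$ and $N$. Thus $G_1\cup G_2$ is $(N+1,s+1)$-good, and $N+1=K+k+2$.
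\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEM:restore}]
Let $h=\max\{s+c,2c-1\}$. Take palettes and exponents witnessing that $G-E(J)$ is $(K,s)$-good. Add $h$ to every rank and $2h$ to every exponent, and call the results $A_v$ and $t_e$.

Since $\D(G)\le K$, we can choose $B_v\subseteq\{h,\dots,h+K-1\}\setminus A_v$ with $|B_v|=d_J^-(v)$. Define palettes for $G$ by
$$A'_v=A_v\cup B_v\cup\{0,\dots,d_J^+(v)-1\}.$$
Call the ranks in the last set \emph{small}. Let $R$ be the coefficient of $\prod_{e\notin E(J)}x_e^{t_e}$ in $P_{A'}$. It is a polynomial in the variables of $J$. Let $R'$ consist of the terms of $R$ in which each of these variables has exponent at least $h$.

Consider a ranking which contributes to $R'$. An edge with a small rank has sum at most $h+K+c-2$, which is less than $2h+K-1-s$. So small ranks occur only on edges of $J$. No edge of $J$ has two small ranks, since $2c-2<h$. There are $|E(J)|$ small ranks in all, so each edge of $J$ has exactly one.

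Orient each edge of $J$ away from the end with the small rank. This orientation has the same out-degrees as the given one. Two such orientations differ on a union of directed cycles, and the given one is acyclic, so they are equal. It follows that
$$R'=\pm\,\Phi\cdot\prod_v\det\big(x_e^{\,a}\big)_{e\in\delta_J^+(v),\ 0\le a<d_J^+(v)},$$
where $\delta^+_J(v)$ is the set of edges of $J$ leaving $v$, and $\Phi$ is the coefficient of $\prod_{e\notin E(J)}x_e^{t_e}$ in
$$\prod_v\det\big(x_e^{\,a}\big)_{e\ni v,\ e\notin\delta_J^+(v),\ a\in A_v\cup B_v}.$$

In this last product, each variable of $J$ occurs only in the factor at the head of its edge. Choose a monomial which assigns the exponents $B_v$ to the edges of $J$ entering $v$, for each $v$. Its coefficient in $\Phi$ is, up to sign, the nonzero signed count for $G-E(J)$. So $\Phi\ne0$, and hence $R'\ne0$.

Every exponent in $R'$ is at most $h+K+c-2$, and every $t_e$ is at most $2h+K-1$. Thus $P_{A'}$ has a monomial with all exponents less than $K+2h$, and so $ch'(G)\le K+2h$.
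\end{proof}

\end{document}
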